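# A 6-approximation for the asymmetric TSP, and a toughness theorem for spanning walks in digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study cyclic orderings of the vertices of a digraph in which consecutive vertices are joined by short walks. Minimising the total length is the asymmetric travelling salesman problem. We give a deterministic 6-approximation relative to the Held–Karp relaxation; the best previous factor was about 12.26. For unweighted digraphs the factor is 4, improving 5.83. Each algorithm solves the relaxation and then rounds one circulation. The same method gives a directed version of the toughness theorems of Win and of Jackson and Wormald. It also shows that every connected Eulerian digraph has a Hamiltonian power of exponent $O(\sqrt n)$, which is best possible.

## 1. Introduction

The cube of a connected graph is Hamiltonian [Se, Ka]. Amarilli, Lombardo and Monet [ALM] asked, more generally, for cyclic orderings in which consecutive vertices are joined by walks of prescribed lengths. Kumar, Mari and Sandeep [KMS] proved that in digraphs this problem is NP-complete for every finite nonempty set of lengths. Two quantitative questions remain: how short can the connecting walks be made efficiently, and what prevents them from being short?

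Throughout, $G=(V,A)$ is a strongly connected digraph on $n\ge3$ vertices. A *tour* is a closed walk that visits every vertex.

### Total length

Given arc costs $c\ge0$, the asymmetric travelling salesman problem (ATSP) asks for a cheapest tour. Its Held–Karp relaxation is
$$\mathrm{LP}=\min\{c(x): x\ge 0\text{ is a circulation},\ x(\delta^-(U))\ge1\text{ for all }\emptyset\ne U\subsetneq V\}.$$
Here $\delta^-(U)$ and $\delta^+(U)$ are the sets of arcs entering and leaving $U$.

Svensson [Sv] obtained the first constant factor for vertex-weighted instances. Svensson, Tarnawski and Végh [STV] obtained 506 in general. This was improved to $22+\varepsilon$ and $17+\varepsilon$ by Traub and Vygen [TV1, TV2], and to below 14.7 by Vygen [Vy]. The best previous factor is about **12.26**, due to Hajiaghayi and Yun [HY]. For unweighted digraphs it is $3+2\sqrt2+\varepsilon\approx$ **5.83** [Vy]. The integrality ratio is at least 2 [CGK].

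**Theorem 1.** A deterministic polynomial-time algorithm finds a tour of cost at most $6\,\mathrm{LP}$. In particular, the integrality ratio of the Held–Karp relaxation is at most 6.

**Theorem 2.** If $c(uv)=w(v)$ for vertex weights $w\ge0$, a deterministic polynomial-time algorithm finds a tour of cost at most $\mathrm{LP}+3w(V)\le4\,\mathrm{LP}$.

In an unweighted digraph we therefore find an ordering whose average connecting walk is at most three arcs longer than in the best ordering.

Li [Li, Theorems 1.1 and 1.3] showed that an $\alpha$-approximation for ATSP gives an $(\alpha+\varepsilon)$-approximation for the path version with prescribed endpoints, and likewise for unweighted digraphs. So these path problems have factors $6+\varepsilon$ and $4+\varepsilon$.

### Number of visits and longest walk

Let $b$ assign a positive integer to each vertex. A *$b$-barrier* is a pair $(X,Y)$ of disjoint vertex sets such that $X\neq\emptyset$, $|Y|>b(X)$, and no vertex of $Y$ reaches another in $G-X$. A tour must visit $X$ between any two distinct vertices of $Y$. So a barrier rules out tours that visit each $v$ at most $b(v)$ times.

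For undirected graphs and constant $b$, the absence of a barrier is a toughness condition, and it yields a tour with at most $b+2$ visits per vertex [Wi, JW]. I know of no previous analogue for general digraphs. An, Kleinberg and Shmoys [AKS] bounded the number of visits in terms of the Held–Karp relaxation, losing a factor $O(\log n/\log\log n)$. The recent strong thin tree theorem [OAI] reduces that factor to an unspecified constant.

**Theorem 3.** Suppose $G$ has no $b$-barrier.

- **(a)** Some tour visits each $v$ at most $b(v)+1+2\log_2n$ times. For any $G$ and $b$, such a tour or a barrier can be found in polynomial time.
- **(b)** Some random tour visits each $v$ at most $b(v)+4$ times in expectation.
- **(c)** Some tour visits each $v$ at most $Cb(v)$ times, where $C$ is an absolute constant.

The power $G^k$ has an arc $uv$ whenever $1\le\operatorname{dist}_G(u,v)\le k$. Let $h(G)$ be the least $k$ for which $G^k$ is Hamiltonian. Let $\sigma(G)$ be the least $k$ for which $G^k$ has no 1-barrier.

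**Corollary 4.**

- **(i)** $\sigma(G)\le h(G)\le 2C\sigma(G)$.
- **(ii)** If $G$ is Eulerian and has no parallel arcs, then $h(G)\le4\sqrt n+8\log_2n+6$.

Part (i) is a directed substitute for the theorem on cubes: up to a constant factor in the exponent, barriers are the only obstruction. For (ii), Colón and Urschel [CU] proved $h(G)\le\lceil\frac12\sqrt n\log_2^2n\rceil$ and gave examples with $h(G)=\Omega(\sqrt n)$. The worst case is therefore $\Theta(\sqrt n)$.

Only Theorem 3(c) and Corollary 4(i) use the preprint [OAI]. We do not address the classification of infinite length sets left open in [KMS].

### Method and credit

The ATSP algorithms cited above rely on Svensson's iterative procedure for merging subtours. We replace that procedure. We delete a path whose cost bounds the diameter, and recurse on the remaining strong components. The deleted path pays for one detour from anywhere in its component. A single circulation then places all the detours, and the recursive structure forces connectivity.

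Several ingredients are borrowed. Auxiliary nodes that force a circulation to enter a set come from [Sv]. Laminar costs, backbones, and doubling the LP solution after splitting it into two layers come from [STV]. Using a most expensive "nice" path as a backbone comes from [TV1]. The recursion on strong components resembles the definition of cycle rank [Eg].

## 2. Preliminaries

A vertex set is *strong* if it induces a strongly connected digraph. A path may be a single vertex.

Given a collection of closed walks, call two vertices *equivalent* if they lie in the same component of the union of the walks. An unvisited vertex forms its own class. Every class is strong. If there is only one class, Euler's theorem combines the walks into a tour.

We use two standard facts about circulations with arc bounds $\ell\le u$ [Sch].

- **Hoffman's theorem.** A feasible circulation exists unless some set $U$ has $\ell(\delta^-(U))>u(\delta^+(U))$. One of the two can be found in polynomial time.
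- **Integrality.** If the bounds are integral and feasible and the costs are nonnegative, an integral minimum-cost circulation can be found in polynomial time. It decomposes into cycles.

Bounds and costs on nodes are handled by splitting each node into an arc.

An **elimination forest** of $U\subseteq V$ is built as follows. Its roots are the strong components of $G[U]$. Each set $S$ in the forest, called a *block*, is given a nonempty *territory* $T_S\subseteq S$. Its children are the strong components of $G[S\setminus T_S]$. The territories partition $U$.

**Lemma 5.** The blocks of an elimination forest have linear orders $\prec^+$ and $\prec^-$ with these properties.

1. In both orders, each block precedes its proper ancestors.
2. If an arc leaves $S$ and has its head in $T_{S'}$, then $S\prec^+S'$.
3. If an arc enters $S$ and has its tail in $T_{S'}$, then $S\prec^-S'$.

*Proof.* Order the roots, and each set of siblings, so that all arcs between them go forward. Let $\prec^+$ be the resulting postorder. In property 2, $S'$ is not contained in $S$. So either $S'$ is a proper ancestor of $S$, or the two blocks lie in distinct siblings or roots that are joined by the given arc. In both cases $S\prec^+S'$. Reversing all arcs gives $\prec^-$. ∎

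## 3. Vertex weights: proof of Theorem 2

Take an elimination forest of $V$ and a path $P_S$ in $G[T_S]$ for each block $S$. Form a network $N$ from $G$ by adding a *hub* $p_S$ for every block $S\ne V$, with the following arcs:

- $u\to p_S$ for each $u\notin S$ that has an out-neighbour in $S$;
- $p_S\to v$ for each $v\in S$;
- $p_S\to p_{S'}$ for each block $S'\subsetneq S$.

We *realise* a cycle of $N$ as a closed walk of $G$ by replacing each passage through a hub $p_S$ as follows.

1. If the preceding node is a vertex $u$, take an arc from $u$ into $S$, and then a path in $G[S]$ to the start of $P_S$.
2. Follow $P_S$.
3. Take a path in $G[S]$ to the next node. If that node is a hub $p_{S'}$, go to the start of $P_{S'}$.

**Lemma 6.** Suppose that a collection of closed walks contains, for every hub, the realisation of a cycle through it. Suppose also that each territory lies in one class. Then there is only one class.

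*Proof.* The realisation of a cycle through $p_S$ meets $T_S$. It also meets $V\setminus S$, because the node before $p_S$ is a vertex outside $S$ or the hub of a proper ancestor, whose territory is disjoint from $S$.

Let $Z$ be a class and let $S$ be the smallest block containing it. If $Z$ missed $T_S$, then $Z$, being strong, would lie in a child of $S$. So $Z$ meets $T_S$ and hence contains it. If $S\ne V$, then $Z$ also contains a vertex outside $S$, a contradiction. Thus every class contains $T_V$. ∎

Now let $w\ge0$ be vertex weights. The weight of a path is the total weight of its vertices. Build the forest from the top down. In a block $S$, take a lightest $u$–$v$ path in $G[S]$ for every pair $u,v\in S$. Let $P_S$ be the heaviest of these paths, let $D_S$ be its weight, and put $T_S=V(P_S)$. Then
$$\sum_S D_S=w(V).$$

With lightest paths in steps 1 and 3, a passage through $p_S$ costs at most $3D_S$. We also close $P_V$ into a closed walk of cost at most $2D_V$. Lemma 6 now gives the following.

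**Lemma 7.** For this forest, let $f$ be an integral circulation in $N$ that passes exactly once through each hub and $f(v)$ times through each vertex $v$. Then $f$ yields a tour of cost at most $\sum_v w(v)f(v)+3w(V)$. ∎

*Proof of Theorem 2.* Let $x$ be an optimal LP solution. For each block $S\ne V$, choose $Z_S\subseteq\delta^-(S)$ with $x(Z_S)=1$, splitting one arc into two parallel copies if necessary.

Reroute the flow on each arc $e=uv$ through the hubs $p_S$ with $e\in Z_S$, from the largest block to the smallest. These blocks contain $v$ and not $u$, so the route exists in $N$.

The result is a circulation with flow 1 through every hub and unchanged flow through every vertex. By integrality, we can find $f$ as in Lemma 7 with $\sum_v w(v)f(v)\le\mathrm{LP}$. Finally, the singleton constraints give $w(V)\le\mathrm{LP}$. ∎

## 4. Arbitrary costs: proof of Theorem 1

### 4.1 Laminar costs

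We use the standard reduction to strongly laminar instances. A family is *laminar* if any two members are nested or disjoint.

**Proposition 8** ([STV, TV1]; see [TV2, Theorem 7.4]). In polynomial time one can compute an optimal LP solution $x$, a laminar family $\mathcal M$ of nonempty proper subsets of $V$, and weights $y_M\ge0$ with the following properties, once the arcs with $x_e=0$ are deleted.

- Every $M\in\mathcal M$ is strong and has $x(\delta^-(M))=1$.
- Every circulation has the same cost under $c$ as under $c'(e)=\sum_{M:\,e\in\delta^-(M)}y_M$.

The usual formulation charges $y_M/2$ for entering $M$ and $y_M/2$ for leaving it, which is the same on circulations.

From now on $x>0$ and $c=c'$. Thus $\mathrm{LP}=\sum_M y_M$.

### 4.2 Blocks, spines and regions

Call a strong set $S$ *admissible* if $\mathcal M\cup\{S\}$ is laminar.

**Lemma 9** (the nice paths of [TV1]). If $S$ is admissible and $u,v\in S$, we can find a $u$–$v$ path in $G[S]$ that enters each $M\in\mathcal M$ at most once.

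*Proof.* Start with any $u$–$v$ path in $G[S]$. Process the members $M\subsetneq S$ in order of decreasing size. If the path meets $M$, replace the part between its first and last vertices in $M$ by a path in $G[M]$. Each earlier set contains $M$ or is disjoint from it. So the path's vertices in each processed set remain consecutive. No other member of $\mathcal M$ can be entered. ∎

We define blocks recursively, starting with $V$. Given an admissible block $S$, fix a path as in Lemma 9 for every pair of its vertices. The *spine* $P_S$ is the most expensive of these paths. Put
$$D_S=c(P_S),\qquad \mathcal M_S=\{M\in\mathcal M: M\subsetneq S,\ M\cap V(P_S)\ne\emptyset\},$$
$$T_S=V(P_S)\cup\bigcup_{M\in\mathcal M_S}M.$$
All distances in $G[S]$ are at most $D_S$.

Assign each vertex of $S\setminus V(P_S)$ to the smallest member of $\mathcal M_S$ containing it, if there is one. Let $R_M$ be the set of vertices assigned to $M$. The unassigned vertices form $S\setminus T_S$. Call the sets $R_M$ and $S\setminus T_S$ the *cells* of $S$. The strong components of each cell become new blocks.

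**Lemma 10.** Every block is admissible, and $\sum_S D_S\le\mathrm{LP}$.

*Proof.* A member of $\mathcal M_S$ contains or avoids each cell of $S$. Any other member $M\subsetneq S$ misses the spine, so it contains no member of $\mathcal M_S$. By laminarity it lies in a single cell. Being strong, it lies in a single new block. Thus the new blocks are admissible.

By Lemma 9, $D_S\le\sum_{M\in\mathcal M_S}y_M$. A member of $\mathcal M_S$ meets $P_S$, so it lies in no block below $S$. Hence the families $\mathcal M_S$ are pairwise disjoint, and the bound follows. ∎

The spines partition $V$, so there are at most $n$ blocks.

Unlike in Section 3, a territory can now be larger than its spine. We will connect it to the spine by working outwards through the members of $\mathcal M_S$.

A **region** is $V$ or a member of some $\mathcal M_S$. Put $R_V=V\setminus T_V$. The *core* of a region $M$ is $K_M=M\setminus R_M$. Thus $K_V=T_V$. For $M\in\mathcal M_S$, the core consists of the vertices of $P_S$ in $M$ and the members of $\mathcal M_S$ properly contained in $M$. Every core is nonempty.

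Let $\mathcal F_M$ be the elimination forest of $R_M$ that uses the territories $T_S$ defined above. Every block other than $V$ belongs to exactly one such forest. We will use the following fact.

> **(∗)** A block that properly contains $S\in\mathcal F_M$ is either an ancestor of $S$ in $\mathcal F_M$ or a superset of $M$.

### 4.3 Colours and demands

Each region $M$ gets its own red–blue colouring of the arcs. For $M=V$, all arcs are blue.

For $M\ne V$, fix $t\in K_M$. By the LP constraints and the max-flow min-cut theorem, there is a unit flow $g\le x$ from $V\setminus M$ to $t$. Choose it to be a sum of paths that enter $M$ on their first arc and then stay in $M$. Split each arc $e$ into a red copy of weight $g_e$ and a blue copy of weight $x_e-g_e$, discarding copies of weight zero.

To do this for all regions at once, view $e$ as an interval of length $x_e$ and let each region colour an initial subinterval red. This creates at most $|\mathcal M|+1$ copies of each arc.

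Since $x(\delta^-(M))=1$, every region satisfies:

- **(C1)** All arcs entering $M$ are red, and all arcs leaving $M$ are blue.
- **(C2)** The red and blue parts of $x$ are each conserved at every vertex of $R_M$.

For $S\in\mathcal F_M$, let $\mathrm{red}(S)$ and $\mathrm{blue}(S)$ be the weights of the red and blue arcs entering $S$. By (C2), the same weights leave $S$.

These two numbers sum to at least 1, so at most one of them is below $1/2$. For $M\ne V$ we can therefore choose an *active colour* such that
$$\sum\{D_S: S\in\mathcal F_M,\ \mathrm{active}(S)<\tfrac12\}\ \le\ \tfrac12\sum_{S\in\mathcal F_M}D_S.\tag{1}$$
For $M=V$, red is active.

Conditions (C1) and (C2) are preserved by swapping the colours and reversing all arcs. We give the next definitions for the case that red is active. If blue is active, interchange red with blue and "entering" with "leaving".

- A block $B\in\mathcal F_M$ is **bypassed** if it is inclusion-maximal in $\mathcal F_M$ with $\mathrm{red}(B)<1/2$.
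- A block of $\mathcal F_M$ is **light** if it is contained in a bypassed block of $\mathcal F_M$, possibly itself.
- All other blocks of $\mathcal F_M$ are **heavy**.

Heavy blocks have $\mathrm{red}(S)\ge1/2$. In $\mathcal F_M$, every proper ancestor of a heavy or bypassed block is heavy.

For each $S\in\mathcal F_M$, choose a set $Z_S$ of *demand arcs* with $x(Z_S)=1/2$, splitting one more arc if necessary.

- If $S$ is heavy, $Z_S$ consists of red arcs leaving $S$.
- If $S$ is light and lies in the bypassed block $B$, then $Z_S$ consists of arcs entering $S$, none of which is a red arc entering $B$.

The second choice is possible because $x(\delta^-(S))\ge1$ and $\mathrm{red}(B)<1/2$.

The intention is that heavy blocks reach the core by following red arcs forward. Light blocks reach the core or a heavy territory by following arcs backward. The bypasses built next keep these two arguments from depending on each other circularly.

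### 4.4 The network and its cost

The nodes of the network are:

- the vertices of $G$;
- a hub $p_S$ for every block $S\ne V$;
- two further hubs $r_B$ and $q_B$ for every bypassed block $B$.

Draw each arc $e=uv$ as a segment carrying the following points, in this order.

1. An *exit* for every block that $e$ leaves, from smallest to largest.
2. The *midpoint*.
3. An *entry* for every block that $e$ enters, from largest to smallest.

Cut the segment at some of its exits and entries, by two rules.

- **Demand cut.** If $e\in Z_S$, cut it at the point belonging to $S$. Attach both loose ends to $p_S$.
- **Bypass cut.** Let $B\in\mathcal F_M$ be bypassed. If $e$ enters or leaves $B$ and has the active colour of $M$, cut it at the point belonging to $B$. Attach the loose end on the outer side of $B$ to $r_B$, and the one on the inner side to $q_B$.

In the absence of other cuts, the second rule turns an entering arc into $u\to r_B$ and $q_B\to v$. It turns a leaving arc into $u\to q_B$ and $r_B\to v$.

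By the choice of $Z_B$, no point is cut by both rules. The resulting directed *pieces* are the arcs of the network.

The piece containing the midpoint of $e$ costs $c(e)$, and the other pieces cost zero. A passage through $p_S$ costs $3D_S$. A passage through $r_B$ or $q_B$ costs $D_B$. We require flow at least 1 through every $p_S$.

**Lemma 11.** The network has a feasible circulation of cost at most $2\,\mathrm{LP}+4\sum_{S\ne V}D_S$.

*Proof.* Put flow $2x_e$ on every piece of $e$. Flow is conserved at the vertices of $G$ and at each $p_S$. By (C2) it is conserved at $r_B$ and $q_B$.

The pieces cost $2\,\mathrm{LP}$ in total. Each $p_S$ carries $2x(Z_S)=1$, so these hubs cost $3\sum_{S\ne V}D_S$.

Each of $r_B$ and $q_B$ carries $2\,\mathrm{active}(B)<1$, and carries nothing if $B\in\mathcal F_V$. By (1), these hubs cost at most $\sum_{S\ne V}D_S$ in total. ∎

**The algorithm.** Compute an integral minimum-cost feasible circulation and decompose it into cycles. For each $p_S$, *select* one cycle through it. A cycle selected several times is kept once.

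Realise each selected cycle as a closed walk of $G$. A piece of $e=uv$ becomes:

- the arc $e$, if it contains the midpoint;
- the trivial walk at $u$, if it lies before the midpoint;
- the trivial walk at $v$, if it lies after the midpoint.

When two consecutive pieces meet at a hub belonging to a block $S$, the first walk ends in $S$ and the second starts in $S$. At $r_S$ or $q_S$, join them by a shortest path in $G[S]$. At $p_S$, take a shortest path in $G[S]$ to the start of $P_S$, follow $P_S$, and take a shortest path in $G[S]$ to the start of the second walk. In each case the cost of the hub covers the added walk.

Finally, add $P_V$ together with a shortest return path. By Lemmas 10 and 11, the total cost is at most
$$2\,\mathrm{LP}+4\sum_{S\ne V}D_S+2D_V\ \le\ 6\,\mathrm{LP}.$$
All steps take polynomial time. It remains to show that these closed walks have only one class.

### 4.5 Connectivity

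Each spine lies on one of our closed walks.

**Lemma 12.** Let $M$ be a region. Suppose that $T_S$ lies in one class for every $S\in\mathcal F_M$. Then every vertex of $R_M$ is equivalent to a vertex of $K_M$.

*Proof.* Call a vertex, walk or territory *anchored* if its class meets $K_M$. Colours, ancestors and the orders of Lemma 5 refer to $M$ and $\mathcal F_M$. We assume that red is active. The argument does not involve costs, so the other case follows by reversing all arcs and swapping the colours.

**Heavy blocks.** Put $z_S=p_S$ if $S$ is heavy, and $z_S=r_S$ if $S$ is bypassed. We claim that the realisation of every selected cycle through $z_S$ is anchored. We use downward induction along $\prec^+$.

The cycle leaves $z_S$ on a piece of a red arc $e=uv$ leaving $S$. This piece starts at the exit of $S$. By (C1), $v\in M$.

By (∗), every later exit on $e$ belongs to a proper ancestor of $S$, and such an ancestor is heavy. If the piece ends at one of these exits, it ends at $z_{S'}$ for some $S'\succ^+S$, and induction applies.

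Otherwise the piece contains the midpoint, so $v$ lies on the realisation. If $v\in K_M$, we are done. If not, then $v\in T_{S'}$ for some $S'\in\mathcal F_M$, and $S\prec^+S'$. There are two cases.

- *$S'$ is heavy.* By induction, the realisation of a selected cycle through $p_{S'}$ is anchored. It contains $P_{S'}$, and $T_{S'}$ lies in one class. So $v$ is anchored.

- *$S'$ lies in a bypassed block $B$.* We have $v\in B\setminus S$, and $B$ is not a proper ancestor of $S$. So $B$ is disjoint from $S$, and $e$ is a red arc entering $B$. Since $u\in M$, (∗) shows that all earlier entries on $e$ belong to proper ancestors of $B$. These are heavy, so their entries are not cut. The piece therefore ends at $r_B=z_B$. As $S\prec^+S'\preceq^+B$, induction applies.

This proves the claim. In particular, the territory of every heavy block is anchored.

**Light blocks.** Let $S$ be light and contained in the bypassed block $B$. We show that $T_S$ is anchored, by downward induction along $\prec^-$.

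Take a selected cycle through $p_S$. It arrives on a piece of an arc $e=uv\in Z_S$, and this piece ends at the entry of $S$. The arc $e$ is not a red arc entering $B$, so (C1) gives $u\in M$.

By (∗), every earlier entry on $e$ belongs to a proper ancestor of $S$. None of these entries carries a bypass cut, again because $e$ is not a red arc entering $B$. This leaves two cases.

- *The piece starts at $p_{S'}$ for a proper ancestor $S'$.* Then the realisation contains both $P_S$ and $P_{S'}$, and $S\prec^-S'$.

- *The piece contains the midpoint.* Then the realisation contains both $P_S$ and $u$. Either $u\in K_M$, or $u\in T_{S'}$ for some $S'\succ^-S$.

In either case, any block $S'$ that arises has an anchored territory, because it is heavy or by induction. So $T_S$ is anchored.

The territories of $\mathcal F_M$ partition $R_M$, which completes the proof. ∎

*Proof of Theorem 1.* We show by induction on $|S|$ that each territory $T_S$ lies in the class of its spine.

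Consider the members $M\in\mathcal M_S$ in order of increasing size. The core $K_M$ consists of vertices of $P_S$ and smaller members of $\mathcal M_S$, so it lies in the class of $P_S$. All blocks of $\mathcal F_M$ are smaller than $S$, so Lemma 12 applies. It puts $R_M$, and hence all of $M$, in that class. This completes the induction.

In particular, $K_V=T_V$ lies in one class. By Lemma 12 for the region $V$, this class contains every vertex. The closed walks therefore combine into a tour of cost at most $6\,\mathrm{LP}$. ∎

## 5. Barriers: proof of Theorem 3

We return to the network $N$ of Section 3.

**Lemma 13.** For any elimination forest of $V$, we can find in polynomial time one of the following:

- a $b$-barrier;
- an integral circulation in $N$ that passes exactly once through each hub and at most $b(v)+1$ times through each vertex $v$.

*Proof.* Split each node into an arc. Hub arcs have lower and upper bound 1. The arc of a vertex $v$ has capacity $b(v)+1$. All other arcs have infinite capacity.

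Suppose there is no feasible circulation, and let $U$ be the set given by Hoffman's theorem. Let $H$ be the set of hubs whose arcs enter $U$. Let $X$ be the set of vertices whose arcs leave $U$. Then
$$|H|>b(X)+|X|.$$
No arc of infinite capacity leaves $U$. So $N$ has no walk of positive length from $H$ to $H$ whose internal nodes all lie in $V\setminus X$.

It follows that $X\ne\emptyset$, because every hub lies on a cycle whose other nodes are vertices of $G$. It also follows that the blocks of the hubs in $H$ are pairwise disjoint, because nested blocks have an arc between their hubs.

At most $|X|$ of these blocks meet $X$. Choose one vertex from each of the others to obtain a set $Y$ with $|Y|>b(X)$. A path in $G-X$ from the vertex chosen in $S$ to the vertex chosen in another block $S'$ would give a forbidden walk from $p_S$ to $p_{S'}$. So $(X,Y)$ is a barrier. ∎

**Proof of (a).** We maintain a collection of closed walks and a *rank* for each of its classes. Initially there are no walks and all ranks are zero. Let $V_r$ be the union of the classes of rank at most $r$.

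Suppose two classes of the same rank $r$ lie in one strong component of $G[V_r]$. Add a closed walk that meets both and consists of two paths in $G[V_r]$. Give the merged class rank $r+1$. Repeat while possible, which is at most $n-1$ times.

By induction, a class of rank $r$ has at least $2^r$ vertices, and each of its vertices is visited at most $2r$ times. So all ranks are at most $L=\lfloor\log_2n\rfloor$.

At the end, every strong union $S$ of classes contains exactly one class of maximum rank. Take this class as $T_S$. The strong components of $G[S\setminus T_S]$ are again unions of classes. This defines an elimination forest of $V$ in which ranks strictly decrease from parent to child. A vertex of rank $r$ therefore lies in at most $L-r$ blocks other than $V$.

Let $P_S$ be a single vertex of $T_S$, and apply Lemma 13. If it returns a circulation, add the realisations of its cycles to our walks. By Lemma 6 we obtain a tour.

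The passage through $p_S$ consists of two paths, so it adds at most two visits to each vertex of $S$. A vertex $v$ of rank $r$ is thus visited at most
$$2r+(b(v)+1)+2(L-r)=b(v)+1+2L$$
times. ∎

**Proof of (b).** For every $w\ge0$, Lemmas 13 and 7 give a tour of cost at most $\sum_v w(v)(b(v)+4)$.

Let $Q$ be the convex hull of the visit-count vectors of tours, plus the nonnegative orthant. It is a rational polyhedron, because only finitely many of these vectors are coordinatewise minimal. If the vector $(b(v)+4)_{v\in V}$ were outside $Q$, a separating hyperplane would give weights $w\ge0$ contradicting the bound above. So this vector dominates a rational convex combination of visit-count vectors of tours. ∎

**Proof of (c).** The strong thin tree theorem [OAI] states that there is a constant $C_0$ such that every $k$-edge-connected multigraph has a spanning tree containing at most a $C_0/k$ fraction of the edges of each cut. Take $C_0$ to be an integer. We use the rounding of [AGMOS, AKS].

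Let $x_e$ be the expected number of times the random tour in (b) uses $e$. Then $x$ is a rational feasible LP solution with $x(\delta^-(v))\le5b(v)$.

Choose an integer $m\geq1$ such that $mx$ is integral. The undirected multigraph with $mx_e$ copies of each arc $e$ is $2m$-edge-connected. So there is a set $F$ of arcs forming a spanning tree such that, for every $U$,
$$|F\cap(\delta^-(U)\cup\delta^+(U))|\le C_0\,x(\delta^+(U)).$$

By Hoffman's theorem there is a circulation $f$ with $\mathbf 1_F\le f\le\mathbf 1_F+C_0x$. Its flow through $v$ is at most $10C_0b(v)$. By integrality, some integral circulation contains $F$ and satisfies the same vertex bounds. It is connected and spanning, so it gives a tour. Take $C=10C_0$. ∎

## 6. Hamiltonian powers: proof of Corollary 4

We use the following lemma of An, Kleinberg and Shmoys [AKS, Section 3]: if a digraph has a tour visiting every vertex at most $k$ times, then its $(2k-1)$th power is Hamiltonian.

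**(i)** A Hamiltonian digraph has no 1-barrier, so $\sigma(G)\le h(G)$. By Theorem 3(c), $G^{\sigma(G)}$ has a tour with at most $C$ visits per vertex. Hence $h(G)\le(2C-1)\sigma(G)$.

**(ii)** Let $X$ and $Y$ be disjoint, with $|Y|\ge2$, and suppose no vertex of $Y$ reaches another in $G^2-X$. Cut an Euler tour of $G$ at one occurrence of each vertex of $Y$. This gives $|Y|$ arc-disjoint walks, each joining two distinct vertices of $Y$.

Each of these walks contains an arc with both ends in $X$. Otherwise, skipping its vertices in $X$ would give a walk in $G^2-X$. Thus $|Y|\le|X|^2$. Since also $|Y|\le n$, we get $|Y|\le\sqrt n\,|X|$.

So $G^2$ has no $\lceil\sqrt n\rceil$-barrier. By Theorem 3(a), it has a tour with at most $k$ visits per vertex, for some integer $k\le\sqrt n+2+2\log_2n$. Therefore
$$h(G)\le2(2k-1)\le4\sqrt n+8\log_2n+6.\qquad∎$$

## References

- [AGMOS] A. Asadpour, M. Goemans, A. Mądry, S. Oveis Gharan, A. Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. SODA 2010.
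- [AKS] H.-C. An, R. Kleinberg, D. Shmoys. Approximation algorithms for the bottleneck asymmetric traveling salesman problem. arXiv:2012.14233.
- [ALM] A. Amarilli, A. Lombardo, M. Monet. The $S$-Hamiltonian cycle problem. WG 2026; arXiv:2602.16532.
- [CGK] M. Charikar, M. Goemans, H. Karloff. On the integrality ratio for the asymmetric traveling salesman problem. *Math. Oper. Res.* 31, 2006.
- [CU] E. C. Colón, J. Urschel. Hamilton powers of Eulerian digraphs. arXiv:2210.10259.
- [Eg] L. C. Eggan. Transition graphs and the star-height of regular events. *Michigan Math. J.* 10, 1963.
- [HY] M. Hajiaghayi, C. Yun. A common improved bound for asymmetric TSP and path TSP. arXiv:2611.18498.
- [JW] B. Jackson, N. Wormald. $k$-walks of graphs. *Australas. J. Combin.* 2, 1990.
- [Ka] J. Karaganis. On the cube of a graph. *Canad. Math. Bull.* 11, 1968.
- [KMS] H. Kumar, M. Mari, R. B. Sandeep. The complexity of Hamiltonian cycles and paths with prescribed walk lengths. arXiv:2610.18300.
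- [Li] H. Li. Reducing asymmetric path TSP to asymmetric TSP. arXiv:2611.21453.
- [OAI] OpenAI. A polynomial-time construction of strong thin trees. Preprint, September 2026.
- [Sch] A. Schrijver. *Combinatorial Optimization*. Springer, 2003.
- [Se] M. Sekanina. On an ordering of the set of vertices of a connected graph. *Publ. Fac. Sci. Univ. Brno* 412, 1960.
- [STV] O. Svensson, J. Tarnawski, L. Végh. A constant-factor approximation algorithm for the asymmetric traveling salesman problem. *J. ACM* 67, 2020.
- [Sv] O. Svensson. Approximating ATSP by relaxing connectivity. FOCS 2015.
- [TV1] V. Traub, J. Vygen. An improved approximation algorithm for the asymmetric traveling salesman problem. *SIAM J. Comput.* 51, 2022.
- [TV2] V. Traub, J. Vygen. *Approximation Algorithms for Traveling Salesman Problems*. Cambridge University Press, 2025.
- [Vy] J. Vygen. Better approximation guarantee for Asymmetric TSP. arXiv:2603.14334.
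- [Wi] S. Win. On a connection between the existence of $k$-trees and the toughness of a graph. *Graphs Combin.* 5, 1989.
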